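\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hb}{\overline{\mathbb{H}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

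\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{ex}{Example}

\title{Arakawa-Suzuki functors for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every block of Harish-Chandra modules for $U(p,q)$ is equivalent to a Serre subcategory of the modules over a graded affine Hecke algebra of type $B$, one which governs unipotent representations of an odd orthogonal $p$-adic group. The equivalence is an explicit Arakawa-Suzuki functor. It preserves all Ext groups and the Langlands classification, and an irreducible module is unitary if and only if its image is unitary. For $Sp(2\ell,\R)$, $O(p,\ell)$ and $U(\ell,\ell)$ we also prove that the same construction identifies the entire category of finite-dimensional Hecke algebra modules with a subquotient of the category of Harish-Chandra modules.
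\end{abstract}

\section{Introduction}

Zelevinsky~\cite{Z} found that graded nilpotent orbits of type $A$ have the same singularities as Schubert varieties. Arakawa and Suzuki~\cite{AS} explained the resulting equality of multiplicities by an exact functor from category $\mathcal O$ to modules over the graded affine Hecke algebra. Brown~\cite{Br} extended this functor to Whittaker modules and asked for a version for the other classical Lie algebras. Whittaker categories are closely tied to Harish-Chandra modules for complex groups~\cite{MS}, so his question is part of a larger one: to what extent do real and $p$-adic groups have the same categories of representations? In type $A$ much is known. Ciubotaru-Trapa~\cite{CT2} treated $GL(n,\R)$, Chan-Wong~\cite{CW} treated $GL(n,\C)$, and Fujita~\cite{Fu} proved that the Arakawa-Suzuki functor embeds blocks of the deformed category $\mathcal O$ fully faithfully.

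Beyond type $A$, functors to Hecke algebra modules were constructed by Etingof-Freund-Ma~\cite{EFM} and Ciubotaru-Trapa~\cite{CT1}. The latter authors computed them on spherical representations and showed that they take unitary modules to unitary modules. More recently Barchini-Trapa~\cite{BT} matched real and $p$-adic Kazhdan-Lusztig polynomials of classical groups. Deng-Huang-Xu-Zhao~\cite{DHXZ} related the spaces of Langlands parameters, and certain Arthur packets, of $U(p,q)$ and of $p$-adic classical groups. These comparisons suggest that the categories themselves should agree. We prove that they do.

To state the results, let $G$ be one of the groups above, with complexified Lie algebra $\g$ and complexified maximal compact subgroup $K$. In Section~\ref{pairs} we fix a defining representation $V$ of $\g$, a character $\chi$ of $\kk$, and a number $c$. The graded affine Hecke algebra $\HH_\ell(c)$ of type $B_\ell$ acts on
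\[
F(X)=F_\ell(X):=\Hom_K(\chi,\,X\otimes V^{\otimes\ell})
\]
for the modules $X$ that we consider. For $G=U(p,q)$, put
\begin{equation}\label{normal}
n=p+q,\qquad d=p-q,\qquad a=\tfrac{d+1}{2},\qquad \chi={\det}^{a}\boxtimes{\det}^{-a},\qquad c=d+\half .
\end{equation}
Call $\lambda\in\C^n$ \emph{positive} if $\re\lambda_i>0$ for all $i$. Let $\M_\lambda(p,q)$ be the category of modules $X$ with generalized infinitesimal character $\lambda$ such that $X\otimes\det^{-a}$ is a finite length $(\g,K)$-module. After a twist by a power of $\det$, every block of Harish-Chandra modules for $U(p,q)$ lies in some $\M_\lambda(p,q)$ with $\lambda$ positive.

An irreducible $\HH_\ell(d+\half)$-module is labelled by a symplectic multisegment and a local system. A positive $\lambda$ determines a central character $\sigma_\lambda$, and every multisegment with this central character has at least $n$ segments (Lemma~\ref{segments}). Let $\mathcal H_\lambda(p,q)$ be the category of finite-dimensional $\HH_\ell(d+\half)$-modules whose composition factors all have central character $\sigma_\lambda$ and exactly $n$ segments. Here $\ell=\sum_i\lambda_i-d(d+1)/2$.

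\begin{mainthm}\label{A}
Let $\lambda$ be positive and suppose $\M_\lambda(p,q)\ne0$. Then $F:\M_\lambda(p,q)\to\mathcal H_\lambda(p,q)$ is an equivalence of categories with the following properties.
\begin{enumerate}[(1)]
\item $\Ext^i_{(\g,K)}(X,X')\cong\Ext^i_{\HH_\ell(c)}(F(X),F(X'))$ for all $X,X'$ and all $i$.
\item $F$ commutes with parabolic induction. It matches discrete series, tempered modules and standard modules on the two sides.
\item An irreducible $X$ is unitary if and only if $F(X)$ is unitary.
\end{enumerate}
As $(p,q)$ varies with $p+q=n$, each parameter with central character $\sigma_\lambda$ and $n$ segments occurs exactly once as the parameter of some $F(X)$ with $X$ irreducible.
\end{mainthm}

For real $\lambda$, the target is a category of smooth representations of a $p$-adic odd orthogonal group (Corollary~\ref{padic}). Thus the representation theory of $U(p,q)$, including its homological algebra and its unitary dual, is a part of $p$-adic representation theory. The second theorem goes in the other direction and accounts for all Hecke algebra modules. Let $\mathcal C(G)$ be the category of subquotients of the principal series modules $I(Z)$ of Section~\ref{induced}.

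\begin{mainthm}\label{B}
Let $(G,c)$ be $(Sp(2\ell,\R),1)$, or $(O(p,\ell),\frac{p-\ell}2)$ with $p\ge\ell$, or $(U(\ell,\ell),c)$ with $c\in\C$ arbitrary. Then $F$ induces an equivalence from the Serre quotient $\mathcal C(G)/\ker F$ to the category of all finite-dimensional $\HH_\ell(c)$-modules. In particular, $F$ takes irreducible modules in $\mathcal C(G)$ to irreducible modules or zero, and every irreducible $\HH_\ell(c)$-module is obtained exactly once.
\end{mainthm}

For the split groups, $\HH_\ell(c)$ is the graded Iwahori-Hecke algebra of the $p$-adic group of the same type. We do not treat exceptional groups. In the setting of Theorem~\ref{B} we make no claim about Ext groups, or about the converse to the preservation of unitarity.

The functor, its value on principal series, and the ``only if'' part of Theorem~\ref{A}(3) come from~\cite{EFM,CT1}; we include proofs to fix the normalizations. The new steps are as follows. Invariant theory shows that $\End(F)$ is generated by the Hecke algebra and $Z(\g)$, and for positive $\lambda$ the center is redundant. The geometry of the nilpotent cone then identifies the image of $F$, by a method close to Kato's~\cite{Ka}. Finally, Vogan's deformation of Hermitian forms~\cite{Vo} never leaves the positive region, so the argument of Barbasch-Moy~\cite{BM} applies across the functor.

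Section~\ref{real} treats Harish-Chandra modules, Section~\ref{hecke} treats Hecke algebra modules, and Section~\ref{main} contains the proofs of the two theorems.

\section{The category of Harish-Chandra modules}\label{real}

\subsection{Classical symmetric pairs}\label{pairs}

Write $\g=\kk\oplus\s$ for the Cartan decomposition. We consider three cases.
\[
\begin{array}{c|c|c|c|c|c}
&G&K&V=V_+\oplus V_-&\chi&c\\ \hline
\text{(U)}&U(p,q)&GL_p\times GL_q&(\C^p)^*\oplus(\C^q)^*&\det^a\boxtimes\det^{-a}&a+\frac{p-q}2\\
\text{(O)}&O(p,\ell)&O_p\times O_\ell&\C^p\oplus\C^\ell&1\boxtimes\det&\frac{p-\ell}2\\
\text{(Sp)}&Sp(2\ell,\R)&GL_\ell&\C^\ell\oplus(\C^\ell)^*&\det^{-1}&1
\end{array}
\]
Let $J$ act by $\pm1$ on $V_\pm$. It commutes with $K$ and anticommutes with $\s$. In case (U) we allow any $a\in\C$, and we work with $\g$-modules $X$ such that $X\otimes\chi^{-1}$ is an algebraic $K$-module. For $2a\in\Z$ these are the $(\g,K)$-modules twisted by $\det^a$. In general they are modules for the universal cover of $G$. We keep the words ``$(\g,K)$-module'' and ``$K$-type'' for these twisted objects.

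We use the invariant form $\tr_V$ in case (U) and $\half\tr_V$ in the other cases. Let $C\in Z(\g)$ be the Casimir element which acts by $\half\sum\lambda_i^2$ at infinitesimal character $\lambda$. Infinitesimal characters are normalized so that the trivial module has infinitesimal character $\rho$.

\subsection{Induced modules}\label{induced}

Let $\Ind$ denote normalized induction from a real parabolic subalgebra $\q$ with Levi factor $\mathfrak l$. We use three standard properties~\cite{Kn}.
\begin{enumerate}[(i)]
\item $\Ind$ is exact, and $\Ind(Z)\otimes V\cong\Ind(Z\otimes V)$.
\item Evaluation at the identity gives $\Hom_K(\chi,\Ind Z)\cong\Hom_{K\cap L}(\chi,Z)$.
\item If the nilradical acts trivially on $Z$, then $Z(\g)$ acts on $\Ind Z$ through the Harish-Chandra homomorphism $Z(\g)\to Z(\mathfrak l)$.
\end{enumerate}

In case (U), the maximal Levi factor $GL(1,\C)\times U(p-1,q-1)$ has complexified Lie algebra $\mathfrak{gl}_1\oplus\mathfrak{gl}_{n-2}\oplus\mathfrak{gl}_1$. Let $X_0$ be a module for $U(p-1,q-1)$, with the same value of $a$. We write $(\alpha,\beta)\rtimes X_0$ for the module induced from $X_0$, with the two copies of $\mathfrak{gl}_1$ acting by $\alpha$ and $\beta$. The circle in $GL(1,\C)$ acts with weight $\alpha+\beta\in\Z$. We allow $\alpha,\beta$ to be endomorphisms of $X_0$, provided that $\alpha+\beta$ is an integer scalar.

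For the groups of Theorem~\ref{B}, let $MA$ be a minimal Levi factor, and let $\nu_1,\dots,\nu_\ell$ be the standard basis of $\aaa$. For a finite-dimensional $\C[\nu_1,\dots,\nu_\ell]$-module $Z$, let $I(Z)$ be the module induced from $Z$. Here $M$ acts trivially in cases (O) and (Sp). In case (U) each circle in $M$ acts with weight $1$, so that $(\alpha_k,\beta_k)=(\half+\nu_k,\half-\nu_k)$. The category $\mathcal C(G)$ of subquotients of the $I(Z)$ is abelian.

\subsection{Irreducible modules and signatures for $U(p,q)$}\label{langlands}

Assume \eqref{normal}. A \emph{pairing} of $\lambda$ is a partition of its entries into pairs $(\alpha_k,\beta_k)$, $1\le k\le r$, with $\alpha_k+\beta_k\in\Z$, and distinct integers $\kappa_1,\dots,\kappa_{n-2r}$. The discrete series of $U(p-r,q-r)$ have infinitesimal characters of the form $\kappa$. By the Langlands classification, an irreducible module is either a discrete series or a quotient of
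\begin{equation}\label{std}
(\alpha_1,\beta_1)\rtimes\cdots\rtimes(\alpha_r,\beta_r)\rtimes X_0,\qquad \re(\alpha_1-\beta_1)\ge\cdots\ge\re(\alpha_r-\beta_r)\ge0,
\end{equation}
with $r\ge1$ and $X_0$ a discrete series, and it is not both. The irreducible tempered modules are the summands of the modules \eqref{std}, with $r\ge 0$, in which all the real parts vanish. Every irreducible module also embeds in a minimal principal series.

Let $\mathcal R_m$ be the group of virtual $K$-characters spanned by the objects of $\M_\lambda(p,q)$, for all positive $\lambda$ with $\sum\lambda_i=m$. If $X$ has a nondegenerate invariant Hermitian form, let $X^+$ and $X^-$ be the $K$-characters of its positive and negative parts.

\begin{prop}\label{signature}
\begin{enumerate}[(a)]
\item $\mathcal R_m$ is spanned by the $K$-characters of irreducible tempered modules with real positive infinitesimal character.
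\item If $X\in\M_\lambda(p,q)$ is irreducible and Hermitian, and $\lambda$ is positive, then $X^\pm\in\mathcal R_m$, where $m=\sum\lambda_i$.
\end{enumerate}
\end{prop}

\begin{proof}
The key observation is that moving $\alpha_k$ and $\beta_k$ towards their average preserves positivity. Standard modules span the Grothendieck group, and each is induced from a limit of discrete series. Replacing every $\alpha_k$ and $\beta_k$ by their average leaves the $K$-character unchanged. This gives (a).

For (b) we follow the deformation argument of~\cite[\S3]{Vo}. If $X$ is a quotient of \eqref{std}, with $r\geq0$, put $h(X)=\half\sum(\alpha_k+\beta_k)^2+\sum\kappa_j^2$. Then
\[
\textstyle\sum_i(\re\lambda_i)^2=h(X)+\half\sum_k(\re(\alpha_k-\beta_k))^2 .
\]
The other composition factors of the standard module of $X$ have shorter Langlands exponent, and hence larger $h$. For positive $\lambda$ with sum $m$, the function $h$ takes finitely many values. We argue by descending induction on $h$.

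Let $I_t$, $0\le t\le1$, be the family obtained from the standard module of $X$ by multiplying each $\re(\alpha_k-\beta_k)$ by $t$. Every $I_t$ has positive infinitesimal character. By~\cite[\S3]{Vo}, the $I_t$ carry an analytic family of invariant Hermitian forms, nondegenerate for all but finitely many $t$. The signature on either side of a point $t$ is the sum of the signatures of the Jantzen layers of $I_t$, with the forms on some layers negated. The signature of a layer is a sum of signatures of irreducible Hermitian composition factors and of terms $(Y,Y)$ with $Y$ a composition factor.

For $t>0$ the top layer is the Langlands quotient. By induction all other layers contribute elements of $\mathcal R_m$. At $t=0$ every composition factor is tempered, hence unitary, so all layers contribute elements of $\mathcal R_m$. Moving from $t=0$ to $t=1$ gives $X^\pm\in\mathcal R_m$.
\end{proof}

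\section{Graded affine Hecke algebra modules}\label{hecke}

\subsection{Graded affine Hecke algebras}

Let $W$ be the group of signed permutations, with simple reflections $s_1,\dots,s_\ell$, where $s_\ell$ is the last sign change. The algebra $\HH=\HH_\ell(c)$ is generated by $\C[W]$ and $\C[x_1,\dots,x_\ell]$, with relations
\[
s_kx_k-x_{k+1}s_k=1\quad(k<\ell),\qquad s_\ell x_\ell+x_\ell s_\ell=2c,
\]
and $s_k$ commutes with every $x_j$ that it fixes. Its center is $Z(\HH)=\C[x_1,\dots,x_\ell]^W$~\cite{L4}. We identify $\HH_\ell(c)$ with $\HH_\ell(-c)$ by $s_\ell\mapsto-s_\ell$.

Let $s^\pm_{j\ell}$ be the reflection in $x_j\pm x_\ell$, and put
\[
\tilde x=x_\ell-cs_\ell-\half\textstyle\sum_{j<\ell}(s^+_{j\ell}-s^-_{j\ell}).
\]
For real $c$, the star operation which defines unitarity is determined by $w^*=w^{-1}$ and $\tilde x^*=-\tilde x$; see~\cite{BC}.

A \emph{segment} is a sequence $\Delta=[z,z+m-1]=(z,z+1,\dots,z+m-1)$. Let $\HH'\subset\HH$ be generated by $S_m\times W(B_{\ell-m})$ and all the $x_k$. For an $\HH_{\ell-m}(c)$-module $Y$, put
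\[
\Delta\rtimes Y=\Hom_{\HH'}(\HH,\mathrm{St}(\Delta)\otimes Y),
\]
where $S_m$ acts on $\mathrm{St}(\Delta)$ by the sign character and $x_k$ acts by $z+k-1$ for $k\le m$. We allow $z$ to be an endomorphism of $Y$. This module is isomorphic to $\HH\otimes_{\HH'}(\mathrm{St}(-\Delta)\otimes Y)$. We write $\Delta(\alpha,\beta)=[\half-\alpha,\beta-\half]$, a segment of length $\alpha+\beta$.

\subsection{Classification of irreducible modules}\label{classification}

Let $c=d+\half$ with $d\in\Z$. Put $d^+=\max(d,-d-1)$, so that $|c|=d^++\half$, and put $N=2\ell+d^+(d^++1)$. Then $\HH$ is Lusztig's algebra for the group $\mathbf G=Sp(N,\C)$ and the cuspidal local system on the orbit with Jordan blocks $2,4,\dots,2d^+$ in the Levi subgroup $(\C^\times)^\ell\times Sp(d^+(d^++1))$~\cite[2.13]{L1}. As $d^+$ varies, these are all the cuspidal data for $\mathbf G$.

A central character $(x_k)$ corresponds to the semisimple element $\sigma\in\mathfrak{sp}_N$ whose eigenvalues are the $\pm x_k$ together with the entries of $\Delta(j,j)$ for $1\le j\le d^+$. The centralizer of $\sigma$ has finitely many orbits $\OO$ on $\{y:[\sigma,y]=y\}$. An orbit is determined by its multisegment, which lists the eigenvalues of $\sigma$ along the Jordan blocks of $y$. This multisegment has the form
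\begin{equation}\label{multi}
\textstyle\sum_{k=1}^r(\Delta_k+(-\Delta_k))+\sum_j\Delta(\kappa_j,\kappa_j),
\end{equation}
with distinct positive integers $\kappa_j$. The component group of the stabilizer has one factor $\Z/2$ for each distinct segment of even length with $\Delta=-\Delta$. We use the following results.

\begin{enumerate}[(H1)]
\item The pairs $(\OO,\LL)$, with $\LL$ an irreducible equivariant local system, parametrize the irreducible modules $Y(\OO,\LL)$ with central character $\sigma$, taken over all values of $d^+$. The module $Y(\OO',\LL')$ is a composition factor of a standard module attached to $\OO$ if and only if $\IC(\OO',\LL')$ has nonzero stalks on $\OO$. In particular this forces $\OO\subset\overline{\OO'}$~\cite[8.18, 10.7]{L2}.

\item The discrete series are the modules whose weights satisfy $\re(x_1+\dots+x_k)<0$ for all $k$. They are the $Y(\OO,\LL)$ with $r=0$ in \eqref{multi}. Let $Y_0$ be a discrete series with multisegment $\sum\Delta(\kappa_j,\kappa_j)$. Then $\Delta_1\rtimes\cdots\rtimes\Delta_r\rtimes Y_0$ has the same composition factors as a sum of standard modules attached to \eqref{multi}, and each standard module attached to \eqref{multi} occurs for some $Y_0$. For generic positions of the $\Delta_k$, these induced modules are irreducible and are exactly the standard modules \cite[\S1]{L3},~\cite[\S3]{AMS}.

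\item The Langlands classification recalled in Section~\ref{langlands} holds for $\HH$, with $\Delta(\alpha_k,\beta_k)$ in place of $(\alpha_k,\beta_k)$ in \eqref{std}~\cite{Ev}.

\item The restrictions to $W$ of the irreducible tempered modules with real central character are linearly independent~\cite[Theorem 6.5]{So1}.
\end{enumerate}

Let $\lambda\in\C^n$ be positive. A pairing of $\lambda$ gives a multisegment \eqref{multi} with $\Delta_k=\Delta(\alpha_k,\beta_k)$. Its $n$ segments have right endpoints $\lambda_i-\half$. Let $\sigma_\lambda$ be the corresponding semisimple element. (If $\lambda$ has no pairing, then $\M_\lambda(p,q)=0$.)

\begin{lem}\label{segments}
The class of $\sigma_\lambda$ is independent of the pairing, and it determines $\lambda$. Every multisegment with central character $\sigma_\lambda$ has at least $n$ segments. Those with exactly $n$ segments are those which come from pairings of $\lambda$, and their orbits form an open set $U_\lambda$. The number of pairs $(\OO,\LL)$ with $\OO\subset U_\lambda$ does not change when $\lambda$ is replaced by $\lambda+(1,\dots,1)$.
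\end{lem}

\begin{proof}
Let $D(u)$ be the multiplicity of the eigenvalue $u$. For any multisegment, $D(v-\half)-D(v+\half)$ is the number of segments ending at $v-\half$ minus the number starting at $v+\half$. For a pairing of $\lambda$ it equals $\#\{i:\lambda_i=v\}-\#\{i:\lambda_i=-v\}$, and this determines $D$. When $\re v>0$ it equals $\#\{i:\lambda_i=v\}$. So $D$ determines $\lambda$, and the right endpoints of any multisegment with central character $\sigma_\lambda$ include all the $\lambda_i-\half$. The set $U_\lambda$ is defined by $\dim\ker y\le n$, so it is open. Finally, extending every segment by one step at each end is a bijection on orbits which preserves the component groups.
\end{proof}

Suppose that $\lambda_1>\dots>\lambda_n$ are positive integers. The orbit $\OO_0$ with multisegment $\sum\Delta(\lambda_i,\lambda_i)$ is open, and its local systems are given by signs $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$, one for each segment.

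\begin{lem}\label{signs}
If $\varepsilon_j=\varepsilon_{j+1}$, then $\IC(\OO_0,\varepsilon)$ has nonzero stalks on the orbit $\OO_j\subset U_\lambda$ obtained by pairing $\lambda_j$ with $\lambda_{j+1}$.
\end{lem}

\begin{proof}
Let $f_i(y)$ be the determinant of $y^{2\lambda_i-1}$, as a map from the $(\half-\lambda_i)$-eigenspace of $\sigma_\lambda$ to the $(\lambda_i-\half)$-eigenspace. Both have dimension $i$. The square root of $f_i$ defines an equivariant local system on $\{f_i\ne0\}$. Its restriction to $\OO_0$ has sign $-1$ on exactly the first $i$ segments. If $\varepsilon_j=\varepsilon_{j+1}$, then $\varepsilon$ is a product of such local systems with $i\ne j$. It therefore extends to the smooth open set where $f_i\ne0$ for all $i\ne j$, and this set contains $\OO_j$.
\end{proof}

\subsection{Modules with at most $n$ segments}

Keep $c=d+\half$, and fix $n$. Consider all modules $\Delta_1\rtimes\cdots\rtimes\Delta_r\rtimes Y_0$ in which $Y_0$ is a discrete series with at most $n-2r$ segments and the initial points $z_1,\dots,z_r$ of the $\Delta_k$ are indeterminates. Each is free of finite rank over $\C[z_1,\dots,z_r]$, and so is finitely generated over $Z(\HH)$. There are finitely many of them. Let $\EE$ be their direct sum.

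\begin{prop}\label{truncation}
There is an idempotent $e\in\C[W]$ such that $\Hb=\HH/\HH e\HH$ has the following properties.
\begin{enumerate}[(a)]
\item The idempotent $e$ kills every irreducible module with at most $n$ segments.
\item For all $\Hb$-modules $Y,Y'$ we have $\Ext^\bullet_{\Hb}(Y,Y')=\Ext^\bullet_{\HH}(Y,Y')$.
\item $\EE$ is a faithful $\Hb$-module.
\end{enumerate}
\end{prop}

\begin{proof}
We work with $\mathbf G\times\C^\times$-equivariant complexes on the nilpotent cone of $\mathfrak{sp}_N$, and use these known facts.
\begin{itemize}
\item The generalized Springer sheaf $\KK$ of our cuspidal datum is a semisimple perverse sheaf. The graded algebra $\mathbf H=\Ext^\bullet(\KK,\KK)$ is a $\C[\mathbf r]$-algebra with degree zero part $\C[W]$, and $\HH$ is its specialization at a nonzero value $\mathbf r=r_0$ \cite[8.11]{L2},~\cite{So2}.
\item Let $S$ be a maximal torus in the stabilizer of a nilpotent element $y$. The $S$-equivariant costalk of $\KK$ at $y$ is free over $H^\bullet(BS)$. Its specialization at $(\sigma,r_0)$ is, up to duality, a sum of the standard modules attached to $(\sigma,y)$, each of which occurs \cite[\S8]{L1},~\cite[\S10]{L2}.
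\item Simple perverse sheaves on the nilpotent cone have stalks and costalks in even degrees \cite[24.8]{L6}. There are no Ext groups between sheaves with different cuspidal data \cite{RR,So2}.
\end{itemize}
Call a complex $B$ $!$-even if its costalks lie in even degrees. If $i$ is the inclusion of a closed union of orbits, with open complement $U'$, then for such $B$ the sequence
\begin{equation}\label{parity}
0\to\Ext^\bullet(\KK,i_*i^!B)\to\Ext^\bullet(\KK,B)\to\Ext^\bullet_{U'}(\KK,B)\to0
\end{equation}
is exact. On a single orbit, a $!$-even complex is a sum of even shifts of local systems \cite[\S2]{JMW}.

Let $U$ be the open set of nilpotent elements with at most $n$ Jordan blocks, and let $i$ be the inclusion of its complement. Let $e$ be the projection onto the summands of $\KK$ supported outside $U$. It acts by zero on the costalks at points of $U$, which proves (a).

Let $\mathcal P$ be the class of graded right $\mathbf H$-modules which have a finite resolution by summands of sums of shifts of $e\mathbf H$. It is closed under extensions and under cokernels of injections. For an orbit $j:\OO\hookrightarrow\mathfrak{sp}_N$ outside $U$, put $\nabla(\OO,\LL)=\Ext^\bullet(\KK,j_*\LL)$. The module $\Ext^\bullet(\KK,\IC(\OO,\LL))$ is zero or a summand of a shift of $e\mathbf H$. By \eqref{parity} it surjects onto a shift of $\nabla(\OO,\LL)$, and the kernel is filtered by shifts of modules $\nabla$ for smaller orbits. By induction every $\nabla(\OO,\LL)$ lies in $\mathcal P$. Hence so does $\mathbf I=\Ext^\bullet(\KK,i_*i^!\KK)$, the kernel of the surjection $\mathbf H\to\Ext^\bullet_U(\KK,\KK)$. In particular $\mathbf I\subset\mathbf He\mathbf H$. Since $e\in\mathbf I$, equality holds.

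We claim that $\mathbf H/\mathbf I$ acts faithfully on the sum of the equivariant costalks at points of $U$. Let $\varphi\ne0$ be an element of $\Ext^\bullet_U(\KK,\KK)$. Choose a minimal open union of orbits on which $\varphi$ is nonzero, and a closed orbit $j:\OO\ni y$ in it. By \eqref{parity}, applied on this open set, $\varphi$ comes from a nonzero class $\varphi_0:j^*\KK\to j^!\KK$. Both complexes are sums of shifted local systems, so $\varphi_0$ induces a nonzero map between the free $H^\bullet(BS)$-modules at $y$. The action of $\varphi$ on the costalk is the composite of $\varphi_0$ with the canonical map $j^!\KK\to j^*\KK$. We may choose $S$ to contain a subgroup that contracts the Slodowy slice to $y$. By the localization theorem the canonical map is then invertible over the fraction field of $H^\bullet(BS)$. This proves the claim.

It follows that $\mathbf H/\mathbf I$ is flat over $\C[\mathbf r]$. So the resolution of $\mathbf I$ specializes to a resolution of $\HH e\HH$ by summands of sums of $e\HH$. Hence $\Tor^{\HH}_{>0}(\Hb,Y)=0$ for every $\Hb$-module $Y$. Applying $\Hb\otimes_\HH-$ to a projective resolution of $Y$ gives (b).

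By (H1), (H2) and (a), the idempotent $e$ kills every specialization of $\EE$, so $\EE$ is an $\Hb$-module. Suppose that $h\in\Hb$ kills $\EE$, and lift it to a homogeneous element $\mathbf h\in\mathbf H/\mathbf I$. By (H2), $h$ kills the specialization of each costalk on $U$ at a generic point $(\sigma,r_0)$. By homogeneity $\mathbf h$ kills these costalks. Thus $\mathbf h=0$, which proves (c).
\end{proof}

\subsection{The action of $\HH$ on $F(X)$}\label{action}

Return to the three cases of Section~\ref{pairs}. Number the factors of $X\otimes V^{\otimes\ell}$ from $0$ to $\ell$. Let $P_{jk}$ exchange two copies of $V$, and let $J_k$ act by $J$ on the $k$th copy. Let $C^{(k)}$ be the action of $C$ on $X\otimes V^{\otimes k}$. Let $\Omega_{jk}=\Omega^\kk_{jk}+\Omega^\s_{jk}$ be the Casimir tensor acting in positions $j$ and $k$.

For $1\le j<k$ we have $\Omega_{jk}=P_{jk}$ in case (U). In the other two cases $\Omega_{jk}-P_{jk}$ is a multiple of the \emph{contraction}, which factors through $V^{\otimes(\ell-2)}$. Define
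\[
s_k\mapsto-P_{k,k+1}\ \ (k<\ell),\qquad s_\ell\mapsto-J_\ell,\qquad x_k\mapsto C^{(k)}-C^{(k-1)}-\epsilon,
\]
where $\epsilon=0$ in case (U) and $\epsilon=\half$ otherwise. These operators commute with $K$.

\begin{prop}[cf.~\cite{EFM,CT1}]\label{relations}
In cases (O) and (Sp), assume that $F_{\ell-2}(X)=0$. Then these operators make $F(X)$ an $\HH_\ell(c)$-module. If $c$ is real, a nondegenerate invariant Hermitian form on $X$ induces one on $F(X)$, whose positive and negative parts are the $W$-modules $F(X^\pm)$.
\end{prop}

\begin{proof}
The contractions vanish on $F(X)$. The $x_k$ commute, and $x_k=\sum_{j<k}\Omega_{jk}+b$, where $b$ equals $\frac n2$, $\frac{p+\ell-2}2$ or $\ell$ in the three cases. Thus $x_{k+1}=P_{k,k+1}x_kP_{k,k+1}+P_{k,k+1}$, which is the relation for $s_k$.

Let $E$ and $E^*$ run over dual bases of $\kk$. On $\chi$-isotypic vectors, the action of $E$ on the factors $0,\dots,\ell-1$ equals $\chi(E)$ minus its action on the last factor. So $\sum_{j<\ell}\Omega^\kk_{j\ell}$ acts on the last factor as $\sum\chi(E)E^*-\sum E^*E$. The first sum is $-aJ$, $0$ or $-J$ in the three cases. The second is $b+\frac{p-q}2J$, $b+\frac{p-\ell}2J$ or $b$. Therefore
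\[
x_\ell=\textstyle\sum_{j<\ell}\Omega^\s_{j\ell}+cs_\ell\quad\text{on }F(X).
\]
Since $J_\ell$ anticommutes with each $\Omega^\s_{j\ell}$, this gives the relation for $s_\ell$. The remaining relations are clear.

For $j\ge1$ we have $\Omega^\s_{j\ell}=\half(P_{j\ell}-J_\ell P_{j\ell}J_\ell)=\half(s^+_{j\ell}-s^-_{j\ell})$ on $F(X)$. Hence $\tilde x$ acts as $\Omega^\s_{0\ell}$. Give $V$ a positive definite form for which the real points of $\kk$ are skew-adjoint and the real points of $\s$ are self-adjoint. Then $W$ acts unitarily on $X\otimes V^{\otimes\ell}$, and $\Omega^\s_{0\ell}$ is skew-adjoint. The last assertion follows by restricting the form to the $\chi$-isotypic part.
\end{proof}

\section{Main Results}\label{main}

\subsection{Endomorphisms of the functor}

The functor $F$ is represented by the finitely generated projective $(\g,K)$-module
\[
\mathsf P=U(\g)\otimes_{U(\kk)}\bigl(\chi\otimes(V^*)^{\otimes\ell}\bigr).
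\]
Let $A=\End(F)=\End(\mathsf P)^{\mathrm{op}}$. The algebra $Z(\g)^K$ maps to $A$ through its action on $X$.

\begin{prop}\label{generators}
The algebra $A$ is generated by $Z(\g)^K$, the operators $s_k$ and $x_k$, and the contractions in cases (O) and (Sp). An element of $A$ which kills $F(I)$ for every minimal principal series $I$ is zero.
\end{prop}

\begin{proof}
Use the Poincar\'e-Birkhoff-Witt filtration on $\mathsf P$. Since $K$ is reductive, $\operatorname{gr}A$ is the algebra of $K$-equivariant polynomial maps $\s\to\End(V^{\otimes\ell})$. Write $\xi\in\s\subset\End(V)$ for the variable. The first fundamental theorem for general linear and orthogonal groups~\cite{GW} applies to $K$. It shows that $\operatorname{gr}A$ is generated by the $P_{jk}$, the $J_k$, the contractions, the maps $\xi_k$ given by $\xi$ in position $k$, and the traces of words in $J$ and $\xi$.

As $J$ anticommutes with $\xi$, the nonconstant traces are multiples of the $\tr\xi^{2j}$. These are symbols of Gelfand's elements of $Z(\g)^K$. The map $\xi_k$ is the symbol of $x_k$. This proves the first assertion.

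The second is Harish-Chandra's separation argument. The action of an element of $A$ on $F(I)$ is polynomial in the $\aaa$-parameter of $I$. Taken over all representations of $M$, its top degree term is the restriction of the symbol to $\aaa$. The symbol is determined by this restriction, because $K\cdot\aaa$ is dense in $\s$.
\end{proof}

\begin{cor}\label{quotient}
Let $\mathcal D$ be a full subcategory of finite length modules, closed under subquotients and direct sums. In cases (O) and (Sp), assume that $F_{\ell-2}$ vanishes on $\mathcal D$. Suppose that for each $X\in\mathcal D$, every element of $Z(\g)^K$ acts on $F(X)$ as some element of $\HH$. Then $F$ induces a fully faithful functor from $\mathcal D/\ker F$ to $\HH$-modules, and its essential image is closed under subquotients.
\end{cor}

\begin{proof}
By Proposition~\ref{generators}, $A$ and $\HH$ have the same image in $\End F(X)$. So an $\HH$-submodule of $F(X)=\Hom(\mathsf P,X)$ is an $A$-submodule. Since $\mathsf P$ is projective, it equals $F(X')$, where $X'\subset X$ is the sum of the images of its elements. This gives closure under subquotients. Applied to the graph of an $\HH$-map $F(X_1)\to F(X_2)$ inside $F(X_1\oplus X_2)$, it shows that the map comes from a morphism in $\mathcal D/\ker F$. Faithfulness follows from exactness.
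\end{proof}

\subsection{Images of standard modules}

\begin{prop}\label{induction}
In case (U), let $m=\alpha+\beta$. If $0\le m\le\ell$, there is an isomorphism of $\HH$-modules
\[
F_\ell\bigl((\alpha,\beta)\rtimes X_0\bigr)\cong\Delta(\alpha,\beta)\rtimes F_{\ell-m}(X_0),
\]
natural in $X_0$. For other values of $m$ the left side is zero.
\end{prop}

\begin{proof}
Write the induced module as $I=\Ind Z$. As a module for the Levi factor, $V=\C f\oplus V_0\oplus\C f'$, where $Jf=f'$ and $V_0$ is $J$-stable. The line $\C f$ is a quotient of $V$ as a $\q$-module, and tensoring with it lowers $\alpha$ by $1$. The line $\C f'$ is a submodule, and tensoring with it lowers $\beta$ by $1$.

By Frobenius reciprocity, $F(I)=\Hom_{K\cap L}(\chi,Z\otimes V^{\otimes\ell})$. The character $\chi$ is trivial on the circle in $GL(1,\C)$, so exactly $m$ tensor factors must equal $f$ or $f'$. This proves the last assertion. It also shows that $F(I)$, as a $W$-module, is induced from the representation of $S_m\times W(B_{\ell-m})$ on the component in $Z\otimes f^{\otimes m}\otimes V_0^{\otimes(\ell-m)}$. This representation is $\mathrm{sgn}\otimes F_{\ell-m}(X_0)$. Let $\pi$ be the projection onto it.

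We compute $\pi$ one tensor factor at a time. For $k\le m$, use the surjection
\[
\Ind(Z\otimes f^{\otimes(k-1)})\otimes V\to\Ind(Z\otimes f^{\otimes k}).
\]
It commutes with $C$. By property (iii) of Section~\ref{induced}, it carries $x_k$ to
\[
\half\bigl((\alpha-k)^2-(\alpha-k+1)^2\bigr)=k-\half-\alpha.
\]
For $k>m$ we start from a module $Z'$ on which the circle acts trivially. The module $\Ind(Z')\otimes V$ has a filtration with subquotients induced from $Z'\otimes f'$, $Z'\otimes V_0$ and $Z'\otimes f$. The first and last are killed by $F_{\ell-k}$, since the circle has weight $-1$ on them. So $F_{\ell-k}(\Ind(Z')\otimes V)\cong F_{\ell-k}(\Ind(Z'\otimes V_0))$. By (iii) again, $x_k$ becomes the corresponding difference of Casimir operators of $\mathfrak{gl}_{n-2}$.

Each step is natural, and so is compatible with the other $x_j$. Hence $\pi$ is a map of $\HH'$-modules onto $\mathrm{St}(\Delta(\alpha,\beta))\otimes F_{\ell-m}(X_0)$. The adjoint map $F(I)\to\Delta(\alpha,\beta)\rtimes F_{\ell-m}(X_0)$ is $\HH$-linear. It is bijective by the description of $F(I)$ as a $W$-module.
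\end{proof}

\begin{prop}[cf.~\cite{CT1}]\label{principal}
For the groups of Theorem~\ref{B}, there is a natural isomorphism $F(I(Z))\cong\Hom_{\C[x]}(\HH,Z)$, where $x_k$ acts on $Z$ by $-\nu_k$. In cases (O) and (Sp), $F_{\ell-2}$ vanishes on $\mathcal C(G)$.
\end{prop}

\begin{proof}
Case (U) follows by applying Proposition~\ref{induction} $\ell$ times with $m=1$. In the other cases, choose vectors $f_{\pm k}\in V$ on which $\nu_k$ acts by $\pm1$, with $Jf_k=f_{-k}$. For each $k$, the group $M$ contains an element which acts by $-1$ on $f_{\pm k}$ and trivially on the other weight vectors. The character $\chi$ takes the value $-1$ on it.

A tensor of weight vectors can therefore contribute to $F_j(I(Z))=\Hom_M(\chi,Z\otimes V^{\otimes j})$ only if each pair $f_{\pm k}$ is used an odd number of times. So $F_j(I(Z))=0$ for $j<\ell$, and $F_\ell(I(Z))$ is the tensor product of $Z$ with the regular representation of $W$.

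Let $\pi$ be the projection onto the component $Z\otimes f_{-1}\otimes\cdots\otimes f_{-\ell}$, and put $Z_k=Z\otimes f_{-1}\otimes\cdots\otimes f_{-k}$. Filter $\Ind(Z_{k-1})\otimes V$ by the $\aaa$-weights of $V$. The top $k-1$ subquotients correspond to $f_{-1},\dots,f_{-(k-1)}$. They are killed by $F_{\ell-k}$, because $\ell-k$ further tensor factors cannot use the remaining $\ell-k+1$ pairs. The next subquotient is $\Ind(Z_k)$, on which $x_k$ becomes $\half((\nu_k-1)^2-\nu_k^2)-\half=-\nu_k$. Thus $\pi$ is $\C[x]$-linear, and we conclude as in the previous proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
An element of $Z(\g)^K$ acts on $I(Z)$ through a $W$-invariant polynomial in $\nu_1,\dots,\nu_\ell$. By Proposition~\ref{principal}, it acts on $F(I(Z))$ as an element of $Z(\HH)$. The same then holds for all subquotients of $I(Z)$. So Corollary~\ref{quotient} applies to $\mathcal C(G)$. Any finite-dimensional $\HH$-module $Y$ embeds in $\Hom_{\C[x]}(\HH,Y)\cong F(I(Y))$. Since the essential image is closed under submodules, it contains $Y$.
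\end{proof}

\subsection{Images of irreducible modules}

From now on $G=U(p,q)$, with the normalization \eqref{normal}.

\begin{lem}\label{compact}
Suppose that $pq=0$. Let $X$ be the irreducible module whose infinitesimal character is a sequence $\lambda_1>\dots>\lambda_n$ of positive integers. Then $F(X)$ is a discrete series with multisegment $\sum\Delta(\lambda_i,\lambda_i)$. We have $d^+=n$ if $q=0$, and $d^+=n-1$ if $p=0<q$.
\end{lem}

\begin{proof}
Here $\g=\kk$, and $\chi$ has infinitesimal character $(n,\dots,1)$ if $q=0$ and $(n-1,\dots,0)$ if $p=0$. So $X\otimes\chi^{-1}$ is a polynomial representation of degree $\ell$. By Schur-Weyl duality, $F(X)$ is irreducible under $S_\ell$.

The joint eigenvectors of the $x_k$ correspond to the ways of lowering the entries of $\lambda$, one step at a time, to the infinitesimal character of $\chi$. If step $k$ lowers an entry from $v$ to $v-1$, then $x_k=\half-v<0$. So $F(X)$ is a discrete series, and its central character is $\sigma_\lambda$. By (H2) this determines its multisegment.
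\end{proof}

\begin{lem}\label{center}
Let $\lambda$ be positive and $X\in\M_\lambda(p,q)$. Then every element of $Z(\g)$ acts on $F(X)$ as an element of $Z(\HH)$.
\end{lem}

\begin{proof}
For an odd polynomial $B$, let $z_B\in Z(\g)$ act by $\sum_iB(\lambda_i)$ at each infinitesimal character $\lambda$. Put $\phi(u)=B(u+\half)-B(u-\half)$, an even polynomial. We claim that
\begin{equation}\label{telescope}
z_B=\textstyle\sum_{k=1}^\ell\phi(x_k)+\sum_{j=1}^{d^+}B(j)\quad\text{in }A.
\end{equation}
By Proposition~\ref{generators} it suffices to check this on minimal principal series. By Proposition~\ref{induction}, their images are zero or are induced from segments $\Delta(\alpha,\beta)$ and the image of a representation of $U(|d|)$. The sum of $\phi$ over $\Delta(\alpha,\beta)$ telescopes to $B(\alpha)+B(\beta)$. For the compact factor, with infinitesimal character $\kappa$, the eigenvalues described in the proof of Lemma~\ref{compact} give $\sum_iB(\kappa_i)-\sum_{j\le d^+}B(j)$. This proves \eqref{telescope}.

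It remains to see that the $z_B$ generate $Z(\g)$ modulo every power of the maximal ideal of $\lambda$. Identify $\operatorname{Spec}Z(\g)$ with the monic polynomials of degree $n$, so that $\lambda$ corresponds to $f(u)=\prod(u-\lambda_i)$. The odd power sums of the roots determine $f(u)/f(-u)$. So a tangent vector at $f$ on which all $dz_B$ vanish is a polynomial $g$ with $\deg g<n$ and
\[
g(u)f(-u)=g(-u)f(u).
\]
Since $\lambda$ is positive, $f(u)$ and $f(-u)$ are coprime. Thus $f$ divides $g$, and $g=0$. The $dz_B$ therefore span the cotangent space, as required.
\end{proof}

So Corollary~\ref{quotient} applies to $\M_\lambda(p,q)$ for positive $\lambda$.

\begin{thm}\label{irreducibles}
Let $\lambda\in\C^n$ be positive. Then $F$ gives a bijection from the irreducible objects of the categories $\M_\lambda(p,q)$, $p+q=n$, to the modules $Y(\OO,\LL)$ with $\OO\subset U_\lambda$.
\end{thm}

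\begin{proof}
An irreducible $X$ embeds in a minimal principal series. By Proposition~\ref{induction}, Lemma~\ref{compact} and (H2), the image of that principal series has the composition factors of a sum of standard modules attached to an orbit in $U_\lambda$. Since $U_\lambda$ is open, (H1) and Corollary~\ref{quotient} show that $F(X)$ is zero or is some $Y(\OO,\LL)$ with $\OO\subset U_\lambda$. The map is injective on those $X$ with $F(X)\ne0$. For fixed $(p,q)$ this is Corollary~\ref{quotient}, and $d$ is determined by $d^+$ because $d\equiv n\pmod 2$.

We prove surjectivity by induction on $n$, the case $n=0$ being trivial. Suppose first that $Y$ is a composition factor of a standard module attached to an orbit in $U_\lambda$ with $r\ge1$. By (H2) and Lemma~\ref{segments}, $Y$ is a composition factor of
\[
\Delta(\alpha_1,\beta_1)\rtimes\cdots\rtimes\Delta(\alpha_r,\beta_r)\rtimes Y_0
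\]
for some pairing of $\lambda$. By induction $Y_0=F(X_0)$, for a module $X_0$ of some $U(p_0,q_0)$ with $p_0+q_0=n-2r$. By Proposition~\ref{induction}, the displayed module is the image of a module for $U(p_0+r,q_0+r)$. Hence so is $Y$. In this case $d^+\le|d|\le n-2$.

The remaining modules are attached to the open orbit $\OO_0$, with $\lambda$ a sequence of distinct integers. By Lemma~\ref{signs} and (H1), the previous paragraph covers all signs $\varepsilon$ except possibly the two alternating ones. Lemma~\ref{compact} supplies two modules attached to $\OO_0$, with $d^+=n$ and $d^+=n-1$. They were not covered above, so they are the two alternating ones. This proves surjectivity.

It remains to show that $F(X)\ne0$ for every irreducible $X$. Tensoring with $\det^t$, $t\in\Z_{\ge0}$, identifies $\M_\lambda(p,q)$ with $\M_{\lambda+(t,\dots,t)}(p,q)$, and there are finitely many irreducible objects. For large $t$, each of them has a $K$-type of the form $\chi\otimes E$ with $E$ polynomial. The degree of $E$ is the relevant value of $\ell$, as one sees from the action of the center of $\g$. Such an $E$ occurs in $(V^*)^{\otimes\ell}$, so for large $t$ no irreducible object is killed.

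The total number of irreducible objects therefore equals the number of pairs $(\OO,\LL)$ in $U_{\lambda+(t,\dots,t)}$. By Lemma~\ref{segments} this number is independent of $t$. Surjectivity at $t=0$ now shows that no irreducible object is killed at $t=0$.
\end{proof}

\subsection{The equivalence of categories}

\begin{proof}[Proof of Theorem~\ref{A}]
By Corollary~\ref{quotient}, Lemma~\ref{center} and Theorem~\ref{irreducibles}, $F$ is a fully faithful functor from $\M_\lambda(p,q)$ to $\mathcal H_\lambda(p,q)$, and its essential image is closed under subquotients. The last assertion of the theorem is Theorem~\ref{irreducibles}.

\emph{Essential surjectivity.} Let $\Hb$ and $\EE$ be as in Proposition~\ref{truncation}, and let $\m\subset Z(\HH)$ be the maximal ideal of $\sigma_\lambda$. By Proposition~\ref{truncation}(a), every object of $\mathcal H_\lambda(p,q)$ is a quotient of a sum of copies of $\Hb/\m^k\Hb$, for some $k$. Acting on a finite set of generators of $\EE$ over $Z(\HH)$ gives an embedding $\Hb\hookrightarrow\EE^{\oplus s}$, by Proposition~\ref{truncation}(c). By the Artin-Rees lemma, $\Hb/\m^k\Hb$ is a subquotient of $(\EE/\m^{k'}\EE)^{\oplus s}$ for some $k'$. So it suffices to show that $\EE/\m^{k'}\EE$ is in the image of $F$.

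This module is a direct sum of modules $\Delta_1\rtimes\cdots\rtimes\Delta_r\rtimes(Y_0\otimes R)$, where $R$ is a finite-dimensional local quotient of $\C[z_1,\dots,z_r]$. At the closed point of $R$, the multisegment has central character $\sigma_\lambda$ and at most $n$ segments. By Lemma~\ref{segments} it comes from a pairing of $\lambda$. By Theorem~\ref{irreducibles}, $Y_0=F(X_0)$ for a module $X_0$ of a unitary group of rank $n-2r$. This group is $U(p-r,q-r)$, because $d^+$ and the parity of $n$ determine $d$. Induce $X_0\otimes R$ with $\alpha_j=\half-z_j$ and with $\alpha_j+\beta_j$ the length of $\Delta_j$. The result is an object of $\M_\lambda(p,q)$, and by Proposition~\ref{induction} it has the required image.

Thus $F$ is an equivalence. The argument also shows that $\mathcal H_\lambda(p,q)$ is the category of all finite-dimensional $\Hb$-modules killed by a power of $\m$.

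\emph{Proof of (1).} The algebras $U(\g)$ and $\Hb$ are Noetherian. By the Artin-Rees lemma for central ideals, the Yoneda Ext groups in $\M_\lambda(p,q)$ agree with those in the category of all $(\g,K)$-modules. Likewise, those in $\mathcal H_\lambda(p,q)$ agree with those in the category of all $\Hb$-modules. Now apply Proposition~\ref{truncation}(b).

\emph{Proof of (2).} Compatibility with induction is Proposition~\ref{induction}. Assume by induction on $n$ that $F$ matches discrete series for smaller unitary groups. Then it matches the modules \eqref{std} with $r\ge1$ with their counterparts in (H3). On both sides, the discrete series are the irreducible objects which are not quotients of these modules. So discrete series correspond. Irreducible tempered modules correspond because they are the summands of modules unitarily induced from discrete series. Standard modules correspond because they are induced from irreducible tempered modules.

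\emph{Proof of (3).} If $X$ is unitary, then so is $F(X)$, by Proposition~\ref{relations}. Conversely, suppose that $F(X)$ is unitary. The Hermitian dual $X^h$ has the positive infinitesimal character $\bar\lambda$. The proof of Proposition~\ref{relations} identifies $F(X^h)$ with $F(X)^h\cong F(X)$. By Lemma~\ref{segments}, $\bar\lambda$ and $\lambda$ agree up to order, and hence $X^h\cong X$.

Choose an invariant Hermitian form on $X$. The induced form on the irreducible unitary module $F(X)$ is definite, so we may assume that $F(X^-)=0$. By Proposition~\ref{signature},
\[
X^-=\textstyle\sum_ja_j\,\tau_j|_K\qquad(a_j\in\Z),
\]
where the $\tau_j$ are distinct irreducible tempered modules whose infinitesimal characters are real and positive, with the same sum as $\lambda$. By (2), Theorem~\ref{irreducibles} and Lemma~\ref{segments}, the $F(\tau_j)$ are distinct irreducible tempered $\HH$-modules with real central character. The $W$-character of $F(\tau_j)$ depends only on $\tau_j|_K$, so $\sum_ja_jF(\tau_j)|_W=F(X^-)=0$. By (H4) every $a_j$ is zero. Thus $X^-=0$, and $X$ is unitary.
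\end{proof}

\subsection{Consequences for $p$-adic groups}

Let $\mathsf F$ be a $p$-adic field, and let $\lambda$ be real and positive, with $m=\sum\lambda_i$. By~\cite{L4,L5}, the finite-dimensional $\HH_\ell(d^++\half)$-modules with generalized central character $\sigma_\lambda$ form a block of unipotent representations of $SO(2m+1,\mathsf F)$ or of its inner form. This identification preserves Ext groups and temperedness, and it preserves unitarity in both directions~\cite{BM,BC}. Theorem~\ref{A} therefore gives the following.

\begin{cor}\label{padic}
For $\lambda$ real and positive, $\M_\lambda(p,q)$ is equivalent to a Serre subcategory of the finite length smooth representations of $SO(2m+1,\mathsf F)$ or of its inner form. The equivalence preserves all Ext groups, and it matches tempered representations and unitary representations.
\end{cor}

Twisting by $\det$ is a trivial operation for the real group. On the other side it changes the rank of the group, and it gives a statement about Hecke algebras alone.

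\begin{cor}
For $\lambda$ positive, the categories $\mathcal H_\lambda(p,q)$ and $\mathcal H_{\lambda+(1,\dots,1)}(p,q)$ are equivalent. The equivalence extends every segment by one step at each end, preserves all Ext groups, and matches the unitary irreducible modules.
\end{cor}

\begin{proof}
Apply Theorem~\ref{A} to both categories. Tensoring with the unitary character $\det$ replaces each pair $(\alpha_k,\beta_k)$ by $(\alpha_k+1,\beta_k+1)$, and each $\kappa_j$ by $\kappa_j+1$.
\end{proof}

\begin{ex}
Let $X$ be a power of $\det$ whose infinitesimal character is $(s+n-1,\dots,s+1,s)$, with $s$ a positive integer. The self-extensions of $X$ are computed by $H^\bullet(\g,K;\C)$, which is the cohomology of the compact dual symmetric space. So the irreducible unitary $p$-adic representation $\pi$ corresponding to $X$ satisfies
\[
\Ext^\bullet(\pi,\pi)\cong H^\bullet(\mathrm{Gr}(p,\C^{n}),\C).
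\]
For $p=q=s=1$, the representation $\pi$ is the Iwahori-spherical representation of $SO(7,\mathsf F)$ with multisegment $[-\half,\frac32]+[-\frac32,\half]$. It has self-extensions exactly in degrees $0$ and $2$.
\end{ex}

\end{document}
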